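\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\p}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sco}{\mathcal O}
\newcommand{\tH}{\mathrm H}
\DeclareMathOperator{\ch}{ch}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1.}\quad}
\newcommand{\case}[1]{\medskip\noindent{\bf Case #1.}\quad}

\begin{document}

\title[Splitting of Fano bundles]{Splitting of Fano bundles of rank up to
$n-O(\sqrt n\log n)$ on $\p^n$ and on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

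\begin{abstract}
A vector bundle is Fano if its projectivization is a Fano manifold. We show
that, for large $n$, every Fano bundle of rank at most $n-700\sqrt n\log n$ on
the projective $n$-space is a direct sum of line bundles. The same holds on the
$n$-dimensional quadric and on all smooth $n$-dimensional complete
intersections of a given degree. These varieties carry non-split Fano bundles of
rank $n$, so the bound is asymptotically optimal. For projective spaces and
quadrics the rank $2$ case is due to Ancona, Peternell and Wi\'sniewski
[Pacific J. Math. 163 (1994), 17--42]. The proof rests on Newton type
inequalities for the Chern classes of ample bundles.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Vector bundles on $\p^n$ whose rank is small compared with $n$ are expected to
\emph{split}, that is, to be direct sums of line bundles. Hartshorne's
conjecture on complete intersections \cite{ha} predicts this when the rank is
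less than $n/3$. One class in which the problem has been much studied is that of
\emph{Fano bundles}, introduced by Szurek and Wi\'sniewski \cite{sw1}: the
bundles $E$ for which $\p(E)$ is a Fano manifold. We are interested in the least
rank of a non-split bundle in this class.

Let $M\subset\p^N$ be a smooth complex complete intersection of dimension
$n\ge3$, possibly $\p^n$ itself. Let $h$ be the hyperplane class and write
$-K_M=\iota h$. If $E$ is a rank $r$ vector bundle on $M$ with first Chern class
$c_1h$, and $\xi$ is the tautological class on $X=\p(E)$, then
\begin{equation}\label{E:K}
-K_X=r\xi+(\iota-c_1)h .
\end{equation}
In particular every nef bundle with $c_1<\iota$ is Fano. In rank $2$ one has the
following result of Ancona, Peternell and Wi\'sniewski \cite{apw}.

\begin{thm}\label{T:apw}
A rank $2$ Fano bundle on $\p^n$ or on the smooth quadric $Q_n$, $n\ge4$,
splits, apart from explicit exceptions on $Q_4$ and $Q_5$.
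\end{thm}

Mu\~noz, Occhetta and Sol\'a Conde \cite{mos} classified the rank $2$ Fano
bundles on all Fano manifolds with $\tH^2\simeq\tH^4\simeq\Z$. In arbitrary rank
there are classifications of the Fano bundles on $\p^2$ (Szurek and
Wi\'sniewski \cite{sw2}) and of the nef bundles on $\p^n$ with $c_1\le3$
(Peternell, Szurek and Wi\'sniewski \cite{psw}, Ohno \cite{oh}). We know of no
published analogue of Theorem~\ref{T:apw} in any rank $r\ge3$. Our main result
is such an analogue.

\begin{thm}\label{T:main}
For every $d\ge1$ there is an integer $n_0(d)$ with the following property. If
$M$ is a smooth complete intersection of degree $d$ and dimension
$n\ge n_0(d)$, then every Fano bundle on $M$ of rank
\[
r\le n-700\sqrt n\,\log n
\]
is a direct sum of line bundles.
\end{thm}

The bound on the rank cannot be improved by much. Assume $\iota\ge2$. The
quotient of $T_{\p^N}(-1)|_M$ by $N-n$ general sections is a globally generated
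bundle of rank $n$ with $c_1=1$, so it is Fano. It does not split, because its
second Chern character is $-h^2/2$. On $\p^n$ one even has Tango's
indecomposable bundle of rank $n-1$ \cite{ta}, a twist of which is globally
generated with $c_1=n-1$. Thus \emph{the least rank of a non-split Fano bundle
on $M$ is $n-O(\sqrt n\log n)$}.

The theorem also gives a criterion for complete intersections in which the
dimension may be far smaller than the codimension.

\begin{cor}\label{C:zero}
Let $M$ be as in Theorem~\ref{T:main}. Let $Y\subset M$ be a Fano submanifold of
codimension $r$ which is the zero scheme of a section of a nef bundle of rank
$r$. If $\dim Y\ge700\sqrt n\log n$ then $Y$ is a complete intersection.
\end{cor}

Indeed, adjunction gives $c_1<\iota$, so the bundle is Fano.

\medskip

The proof of Theorem~\ref{T:main} has a geometric part and an arithmetic part.
The geometric part (Section~\ref{S:split}) shows that a Fano bundle of rank
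$\le n$ with the Chern classes of a split bundle does split. On projective
spaces and quadrics this holds for every $n\ge3$. For a result of this kind in
rank $2$, see Ballico \cite{ba}.

The arithmetic part (Sections~\ref{S:odd} and~\ref{S:even}) shows that the Chern
roots are integers. We first prove, in Section~\ref{S:general}, that the Chern
classes of an ample bundle satisfy a version of Newton's inequalities whose
strength depends on $n-r$. It follows that only about $\sqrt n$ Chern roots can
be much larger than $\sqrt n$. The box principle then provides an integer valued
polynomial of small degree which is very small at all the roots, and the
Schwarzenberger conditions force it to vanish there. So there are few distinct
roots, and each of them can be examined separately by taking norms.

We do not determine the exact value of the least rank, and we have not computed
$n_0(d)$. The following statement, which Tango's bundle would make sharp, remains
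unproved.

\begin{conj}
Every Fano bundle of rank $\le n-2$ on $\p^n$ splits.
\end{conj}

\begin{notation}
(i) We work over $\C$, and $\log$ is the natural logarithm. We denote by
$\pi:\p(E)\to M$ the bundle of rank one quotients of $E$, and we write $h$ for
$\pi^*h$. Chern classes are taken in rational cohomology.

(ii) A bundle $E$ of rank $r\le n$ has \emph{scalar Chern classes} if
$c_k(E)=c_kh^k$ with $c_k\in\Q$ for all $k$. Its \emph{Chern roots} are then the
complex numbers $y_1,\dots,y_r$ defined by
$\sum_{k=0}^rc_ku^k=\prod_i(1+y_iu)$. For $P\in\C[x]$ we put
$\mu(P)=\sum_iP(y_i)$.

(iii) For $\tau\in\Q$, the twisted bundle $E\langle\tau\rangle$ is \emph{ample}
if $\xi+\tau h$ is ample on $\p(E)$. Its Chern classes are computed as if it
were $E(\tau)$; see \cite[\S6.2, \S8.1]{la}. By \eqref{E:K}, $E$ is Fano if and
only if $E\langle(\iota-c_1)/r\rangle$ is ample.

(iv) A polynomial is \emph{integer valued} if it maps $\Z$ to $\Z$, that is, if
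it is a $\Z$-linear combination of the polynomials $\binom xs$.
\end{notation}

\section{Preliminaries}\label{S:prelim}

In this section we state the less standard results that we quote. We then put
the Schwarzenberger conditions on a complete intersection into the two forms
needed later.

\begin{remark}\label{R:quoted}
(a) (Fulton and Lazarsfeld \cite{fl}.) On a projective manifold of dimension
$n$, the Schur classes of degree $n$ of an ample bundle are nonnegative. The
same holds for ample twisted bundles, since the twist becomes integral on a
Bloch--Gieseker covering; see \cite[\S8.3]{la}.

(b) (Aissen, Schoenberg and Whitney \cite{asw}, Edrei \cite{ed}.) Let $(a_k)$ be
a real sequence with $a_0=1$ and $a_k=0$ for $k<0$. If all minors of the matrix
$(a_{j-i})$ are nonnegative then, near $u=0$,
\[
\sum_ka_ku^k=e^{\gamma u}\prod_i\frac{1+\alpha_iu}{1-\beta_iu},
\]
where $\gamma,\alpha_i,\beta_i\ge0$ and $\gamma+\sum(\alpha_i+\beta_i)=a_1$.

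(c) (Norton \cite[Thm.~1.30]{no}, extending Burgess' bound; see also
\cite{po}.) If $\chi$ is a nontrivial Dirichlet character modulo $q$, there is a
prime $\ell=O_\varepsilon(q^{1/(4\sqrt e)+\varepsilon})$ with
$\chi(\ell)\notin\{0,1\}$. We only use the consequence $\ell=O(q^{1/6})$.

(d) (Atiyah and Hirzebruch \cite[\S2.5]{ah}.) On a finite complex with torsion
free cohomology, the first nonzero component of the Chern character of a virtual
complex vector bundle is an integral class.
\end{remark}

Let $M\subset\p^N$ be a smooth complete intersection of type $(d_1,\dots,d_p)$,
where $p=N-n\ge0$ and all $d_j\ge2$. Its degree is $d=\prod d_j$ and
$\iota=n+1-\sum(d_j-1)$. Only finitely many types have a given degree. By the
Lefschetz theorems, the pair $(\p^N,M)$ is $n$-connected and $\tH^*(M,\Z)$ is
torsion free. The group $\tH^{2k}(M,\Z)$ is generated by $h^k$ for $2k<n$, and
by $h^k/d$ for $2k>n$. So if $n$ is odd, every bundle of rank $\le n$ has scalar
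Chern classes, and the numbers $dy_i$ are algebraic integers. We put
\[
g(w)=\prod_{j=1}^p\frac{(1+w)^{d_j}-1}{w}\in\Z[w],\qquad
\theta=(1+w)\frac{\partial}{\partial w}.
\]
Note that $g(0)=d$.

\begin{lemma}\label{L:schw}
Let $E$ be a bundle of rank $r\le n$ on $M$ with scalar Chern classes, and let
$P$ be an integer valued polynomial of degree $\le a$.

\emph{(a)} If $a\le n/2$ then $\mu(P)\in\Z$.

\emph{(b)} The power series $g(w)^{a+1}\sum_iP(y_i)(1+w)^{y_i}$ has integer
coefficients in degrees $\le n-a$.
\end{lemma}

\begin{proof}
Put $f(w)=\sum_i(1+w)^{y_i}=\sum_s\mu\bigl(\binom xs\bigr)w^s$, so that
$\ch E=f(e^h-1)$. Recall that the Chern character of a topological complex
vector bundle on a projective space is a polynomial in $e^h-1$ with integer
coefficients.

(a) Since $(\p^N,M)$ is $n$-connected, a linear embedding of
$\p^{\lfloor n/2\rfloor}$ in $\p^N$ is homotopic to a continuous map into $M$.
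Pulling back $E$, we see that $f$ has integer coefficients in degrees $\le n/2$.

(b) Let $\rho:M\to\p^n$ be a finite linear projection. The bundle $\rho_*\sco_M$
is the sum of the $\sco(-l_1-\dots-l_p)$ with $0\le l_j<d_j$. The class $\ch E$
is pulled back from $\p^n$. By Grothendieck--Riemann--Roch and the projection
formula, $\ch(\rho_*E)$ is therefore the value at $w=e^h-1$ of
$(1+w)^{-\sum(d_j-1)}g(w)f(w)$. Hence $f\equiv\varphi/g\pmod{w^{n+1}}$ for some
$\varphi\in\Z[w]$.

The operator $\binom\theta b=\frac1{b!}(1+w)^b(\partial/\partial w)^b$ maps
$\varphi/g$ into $g^{-b-1}\Z[w]$, as one sees by expanding
$\varphi(w+z)/g(w+z)$ in powers of $z$. It lowers the order of vanishing at
$w=0$ by at most $b$. Since $P(\theta)f=\sum_iP(y_i)(1+w)^{y_i}$, the assertion
follows.
\end{proof}

When there are few distinct Chern roots, one of them can be isolated at little
cost.

\begin{lemma}\label{L:isolate}
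Assume that $n$ is odd. Let $E$ be a bundle of rank $r\le n$ on $M$ whose Chern
roots take exactly $k$ distinct values, all of modulus $\le7n$. Let $y$ be one
of them. Then there is a nonzero algebraic integer $\beta\in\Q(y)$ such that:

\emph{(i)} all conjugates of $\beta$ have modulus $\le n^{Ck}$, where $C$
depends only on $d$;

\emph{(ii)} $\beta P(y)$ is an algebraic integer for every integer valued
polynomial $P$ of degree $\le n-(p+1)k$.
\end{lemma}

\begin{proof}
Call a power series \emph{$b$-integral} if its coefficients in degrees $\le b$
are algebraic integers. Let $P_y(x)=\prod(dx-dy')$, where $y'$ runs over the
$k-1$ values different from $y$. Its coefficients are algebraic integers. Let
$\beta_0$ be the product of $P_y(y)$ and the multiplicity of $y$. It is a
nonzero algebraic integer. It lies in $\Q(y)$, because the monic polynomial with
the $k$ values as simple roots has rational coefficients and $P_y(y)$ is
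$d^{k-1}$ times its derivative at $y$. Lemma~\ref{L:schw}(b), applied to
$1,x,\dots,x^{k-1}$, shows that $\beta_0g^k(1+w)^y$ is $(n-k)$-integral.

Let $g_0\in\Z[w]$ be the product of the distinct monic irreducible factors of
$g$. Then $g$ divides $g_0^p$, so $\beta_0g_0^{pk}(1+w)^y$ is $(n-k)$-integral.
As $g_0$ has simple roots, all different from $-1$, the ideal
$(g_0,\theta g_0)$ of $\Z[w]$ contains a positive integer $R$.

Suppose that $\beta'g_0^a(1+w)^y$ is $b$-integral, with $a\ge1$ and
$\beta'\in\C$. Applying $d\theta-dy$, we find that
$da\beta'g_0^{a-1}(\theta g_0)(1+w)^y$ is $(b-1)$-integral. Hence so is
$Rda\beta'g_0^{a-1}(1+w)^y$. After $pk$ such steps we find that $\beta(1+w)^y$
is $(n-k-pk)$-integral, where
\[
\beta=(Rd)^{pk}(pk)!\,\beta_0 .
\]
This proves (ii). The conjugates of $\beta_0$ have modulus $\le n(14dn)^k$, and
$k\le n$, which gives (i).
\end{proof}

\section{Some general inequalities}\label{S:general}

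This section locates the Chern roots of an ample twisted bundle. We show first
that certain Toeplitz determinants of its Chern classes are positive. A discrete
maximum principle turns this into Newton type inequalities
(Theorem~\ref{T:newton}), the main result of the section. These bound the number
of large roots.

Here $M$ may be any projective manifold of dimension $n$, with a very ample
class $h$. Let $E$ be a bundle of rank $r\le n$ with scalar Chern classes, and
assume that $E\langle\tau\rangle$ is ample. We put
\[
x_i=y_i+\tau,\qquad
\sigma(u)=\prod_{i=1}^r(1+x_iu)=\sum_k\sigma_ku^k,\qquad m=n-r+1,
\]
and we number the roots so that $|x_1|\ge\dots\ge|x_r|$. Let
\[
D(k,j)=\det(\sigma_{k+b-a})_{1\le a,b\le j},\qquad D(k,0)=1 .
\]
Thus $D(0,j)=1$, $D(k,1)=\sigma_k$ and $D(r,j)=\sigma_r^j$.

The next lemma is an instance of the connection between Hodge--Riemann relations
and Toeplitz matrices found by Macias Marques, McDaniel and Seceleanu
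\cite{mms}. We include the short argument.

\begin{lemma}\label{L:toeplitz}
If $1\le k\le r$, $j\ge1$ and $k+j\le n+1$ then $D(k,j)>0$.
\end{lemma}

\begin{proof}
Restrict $E$ to a general linear section $M'$ of dimension $n'=k+j-1$. Let $X'$
be its projectivization, of dimension $N'=n'+r-1$, and put $\zeta=\xi+\tau h$.
Let $A=\bigoplus A^a$, with $A^a\subset\tH^{2a}(X',\R)$, be the subalgebra
generated by $h$ and $\zeta$. The Chern classes being scalar, $A$ is free over
$\R[h]/(h^{n'+1})$ with basis $1,\zeta,\dots,\zeta^{r-1}$. Hence
$\dim A^a=\dim A^{N'-a}$, and $\dim A^a=a+1$ for $a\le k-1$.

For $2a\le N'$ the map $\zeta^{N'-2a}:A^a\to A^{N'-a}$ is injective by the hard
Lefschetz theorem, hence bijective. So $A$ has a Lefschetz decomposition, with a
one-dimensional primitive part in each degree $a\le k-1$. By the Hodge--Riemann
relations, the form $\int vv'\zeta^{N'-2k+2}$ on $A^{k-1}$ has a determinant of
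sign $(-1)^{k(k-1)/2}$.

In the basis $h^a\zeta^{k-1-a}$, $0\le a<k$, the matrix of this form is
$\deg M'\cdot(s_{n'-a-b})$, where the $s_l$ are the complete symmetric functions
of the $x_i$. Reversing the order of the columns gives
$\det(s_{j-a+b})_{0\le a,b<k}>0$. By the two Jacobi--Trudi formulas this
determinant equals $D(k,j)$.
\end{proof}

\begin{thm}\label{T:newton}
The sequence $\sigma_k\big/\binom{m+k-1}{k}$, $0\le k\le r$, is positive and
log-concave. Consequently
\begin{equation}\label{E:major}
|\sigma(u)|\le(1-\sigma_1|u|/m)^{-m}\qquad\text{for }|u|<m/\sigma_1 .
\end{equation}
\end{thm}

\begin{proof}
Positivity follows from Lemma~\ref{L:toeplitz}. So does the case $m=1$, since
$D(k,2)=\sigma_k^2-\sigma_{k-1}\sigma_{k+1}$. We assume $m,r\ge2$. By the same
lemma, $D$ is positive on $[0,r]\times[0,m]$, so we can define
\begin{align*}
F(k,j)&=\log\frac{D(k,j)^2}{D(k-1,j)D(k+1,j)}&&(0<k<r,\ 0\le j\le m),\\
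G(k,j)&=\log\frac{D(k,j-1)D(k,j+1)}{D(k,j)^2}&&(0\le k\le r,\ 0<j<m).
\end{align*}
At each point of $I=\{0<k<r,\ 0<j<m\}$ we have
\begin{gather}
2F(k,j)+2G(k,j)=F(k,j-1)+F(k,j+1)+G(k-1,j)+G(k+1,j),\label{E:lin}\\
e^{G(k,j)}+e^{-F(k,j)}=1 .\label{E:nonlin}
\end{gather}
The first relation says that second differences in $k$ and in $j$ commute. The
second is the Desnanot--Jacobi identity
\[
D(k,j)^2=D(k-1,j)D(k+1,j)+D(k,j-1)D(k,j+1).
\]
On the boundary, $F(k,0)=G(0,j)=G(r,j)=0$. Moreover $F(k,m)>0$, by the same
identity, because $D(k,m+1)>0$ for $k<r$.

We compare $F$ and $G$ with
\[
F_0(k,j)=\log\frac{(k+j)(k+m-j)}{k(k+m)},\qquad
G_0(k,j)=\log\frac{j(m-j)}{(k+j)(k+m-j)} .
\]
These satisfy \eqref{E:nonlin}. They satisfy \eqref{E:lin} as well, since a
function of $k+j$ or of $k-j$ has equal second differences in $k$ and in $j$.
Their boundary values are $F_0(k,0)=F_0(k,m)=G_0(0,j)=0$ and $G_0(r,j)<0$.

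Put $F^+=\max(F_0-F,0)$ and $G^+=\max(G_0-G,0)$. These functions vanish at the
boundary points just listed. By \eqref{E:nonlin}, at a point of $I$ they are
both zero or both positive. In either case \eqref{E:lin} gives
\[
2F^+(k,j)+2G^+(k,j)\le F^+(k,j-1)+F^+(k,j+1)+G^+(k-1,j)+G^+(k+1,j).
\]
Summing over $I$ and cancelling, we are left with
\[
\sum_k\bigl(F^+(k,1)+F^+(k,m-1)\bigr)+\sum_j\bigl(G^+(1,j)+G^+(r-1,j)\bigr)\le0 .
\]
Hence $F(k,1)\ge F_0(k,1)$, that is,
\[
\frac{\sigma_k^2}{\sigma_{k-1}\sigma_{k+1}}\ge\frac{(k+1)(k+m-1)}{k(k+m)}
\qquad(0<k<r).
\]
This is the asserted log-concavity. It implies
$\sigma_k\le\binom{m+k-1}{k}(\sigma_1/m)^k$, whence \eqref{E:major}.
\end{proof}

\begin{cor}\label{C:roots}
One has $|x_j|\le2e\sigma_1/\min(j,m)$ for $1\le j\le r$.
\end{cor}

\begin{proof}
Put $l=\min(j,m)$ and $t=l/(2\sigma_1)$. By Jensen's formula and
\eqref{E:major},
\[
(t|x_j|)^l\le\prod_i\max(1,t|x_i|)\le\max_{|u|=t}|\sigma(u)|
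\le\Bigl(1-\frac l{2m}\Bigr)^{-m}\le e^l.\qedhere
\]
\end{proof}

\begin{cor}\label{C:limit}
Consider a sequence of triples $(M,E,\tau)$ as above, with $m\to\infty$ and
$\sigma_1\le n+2$. After passing to a subsequence, there are real numbers
$\alpha_1\ge\alpha_2\ge\dots\ge0$ such that
\[
\sum_i\alpha_i\le1\qquad\text{and}\qquad
\max_{i\le r}|x_i/n-\alpha_i|\to0 .
\]
\end{cor}

\begin{proof}
By \eqref{E:major}, the polynomials $\sigma(u/n)$ are bounded on every disc. So
a subsequence converges locally uniformly to an entire function $\sum a_ku^k$,
with $a_0=1$ and $a_1\le1$.

A given minor of $(\sigma_{j-i})$ is zero or a skew Schur function of the $x_i$,
hence a nonnegative combination of Schur functions. Once $n$ exceeds its degree,
it is nonnegative by Remark~\ref{R:quoted}(a), applied to a linear section of
$M$. Thus all minors of $(a_{j-i})$ are nonnegative. By
Remark~\ref{R:quoted}(b) the limit is $e^{\gamma u}\prod(1+\alpha_iu)$, with
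$\alpha_1\ge\alpha_2\ge\dots\ge0$ and $\sum\alpha_i\le1$.

Put $x_i=0$ for $i>r$. Hurwitz' theorem gives $x_i/n\to\alpha_i$ for each $i$.
The convergence is uniform in $i$, because $|x_i|$ decreases with $i$ and
$\alpha_i\to0$.
\end{proof}

\section{The case of numerically split bundles}\label{S:split}

In this section $M\subset\p^N$ is a smooth complete intersection of dimension
$n\ge3$ with $2(\iota-1)\ge N$. This condition holds for $\p^n$ and $Q_n$, and
for any given degree once $n$ is large. We prove the following.

\begin{thm}\label{T:split}
Let $E$ be a Fano bundle of rank $r\le n$ on $M$. If $E$ has the same Chern
classes as $A=\bigoplus_{i=1}^r\sco_M(a_i)$ then $E\simeq A$.
\end{thm}

We say that a bundle is \emph{nef on lines} if its restriction to every line of
$M$ is a sum of line bundles of degrees $\ge0$. The proof is an induction, in
which we either twist by $\sco_M(-1)$ or remove a trivial quotient. Two lemmas
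prepare the second operation, and Proposition~\ref{P:lines} the first.

\begin{lemma}\label{L:surj}
If $E$ is nef on lines, then every nonzero morphism $E\to\sco_M$ is surjective,
and its kernel is nef on lines.
\end{lemma}

\begin{proof}
On each line the morphism is either zero or a split epimorphism. So its zero
locus contains every line that it meets. The lines of $M$ through a point are
defined in $\p^{N-1}$ by $\sum d_j$ equations, hence sweep out a cone of
dimension $\ge\iota-1$. Any two such cones meet, because $2(\iota-1)\ge N$. The
zero locus is therefore empty or equal to $M$.
\end{proof}

The next lemma is a variant of the vanishing theorem of Le Potier and Sommese
\cite[\S7.3]{la}.

\begin{lemma}\label{L:van}
If $E$ is a Fano bundle of rank $r\ge2$ with $c_1<\iota$, then
$\tH^q(E^*(k))=0$ for $q\ge2$ and $k\ge0$.
\end{lemma}

\begin{proof}
By \eqref{E:K}, the divisor $H=(r-1)\xi+(\iota-c_1+k)h$ on $X=\p(E)$ is the sum
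of $-\frac{r-1}{r}K_X$ and a positive multiple of $h$. So it is ample. By the
Akizuki--Nakano theorem, the bundle
\[
\Omega_X^{\dim X-1}(H)\simeq T_X(-\xi+kh)
\]
has no cohomology in degrees $\ge2$. Since $R\pi_*\sco_X(-\xi)=0$, the exact
sequences
\[
0\to T_{X/M}\to T_X\to\pi^*T_M\to0,\qquad
0\to\sco_X\to\pi^*E^*(\xi)\to T_{X/M}\to0
\]
show that $R\pi_*T_X(-\xi+kh)\simeq E^*(k)$.
\end{proof}

The following argument combines two known principles. The hard Lefschetz property
of a divisor class limits the dimension of the locus that it contracts (compare
de Cataldo and Migliorini \cite{dcm}). Virtual counts of curves in a projective
bundle depend only on the Chern classes (Fan \cite{fan}). We prove what we need
of both.

\begin{prop}\label{P:lines}
Let $E$ be a rank $r$ bundle on $M$ which is nef on lines, with $c_1<\iota$.
Assume that $E$ has the same Chern classes as $A=\bigoplus_{i=1}^r\sco_M(a_i)$,
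where all $a_i>0$. Then $E(-1)$ is nef on lines.
\end{prop}

\begin{proof}
The Hilbert scheme $B$ of lines in $M$ is the zero scheme of a section of a
bundle of rank $\sum(d_j+1)$ on the Grassmannian of lines in $\p^N$. Its
expected dimension is $n+\iota-3$. Let $[B]^{\rm vir}$ be the localized top
Chern class of this section \cite[\S14.1]{fu}, and let
$M\xleftarrow{\lambda}U\xrightarrow{\rho}B$ be the universal line. As $E$ is nef
on lines, the sheaves
\[
V=\rho_*\lambda^*E,\qquad
V'=\rho_*\lambda^*E(-1)\otimes\rho_*\lambda^*\sco_M(1)
\]
are locally free of ranks $r+c_1$ and $2c_1$, and their formation commutes with
base change.

Let $Z\subset\p(V)$ be the zero scheme of the composite of the multiplication
$V'\to V$ with the tautological quotient $V\to\sco_{\p(V)}(1)$. Its points are
the pairs consisting of a line $L$ and an epimorphism $E|_L\to\sco_L$, taken up
to a scalar. We have to show that $Z$ is empty. Put $X=\p(E)$ and $v=\dim X$.
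Every component of $Z$ has dimension at least
\[
z=(n+\iota-3)+(r+c_1-1)-2c_1=v-3+\iota-c_1\ge v-2 .
\]

\claim{1} \emph{Every component $Z'$ of $Z$ has dimension $\le v-2$.}

\medskip\noindent
\emph{Indeed}, give $Z'$ its reduced structure and write $\dim Z'=v-2+\delta$.
The epimorphisms define a morphism from $U'=U\times_BZ'$ to $X$, under which the
pullback of $\xi$ comes from $Z'$. The induced morphism
$U'\times_{Z'}U'\to X\times X$ is injective off the diagonal: two points
determine the line, and a morphism $E|_L\to\sco_L$ is determined by its value at
one point. Its image is thus a subvariety of dimension $v+\delta$. The class of
this subvariety is nonzero, and it is killed by the difference of the two
pullbacks of $\xi$. As a correspondence, it gives a nonzero endomorphism
$\Gamma$ of $\tH^*(X,\Q)$ of degree $-2\delta$ which commutes with $\xi$.

There is an isomorphism of graded rings $\tH^*(X,\Q)\simeq\tH^*(\p(A),\Q)$
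matching the tautological classes, and $A$ is ample. So $\xi$ has the hard
Lefschetz property. Suppose that $\delta>0$, and let $\omega\in\tH^a(X,\Q)$ be
primitive, with $a\le v$. Then $\xi^{v-a+1}\Gamma(\omega)=0$, while
$\xi^{v-a+2\delta}$ is injective on $\tH^{a-2\delta}(X,\Q)$. Hence
$\Gamma(\omega)=0$. The Lefschetz decomposition now gives $\Gamma=0$, a
contradiction.

\claim{2} \emph{$Z$ is empty.}

\medskip\noindent
\emph{Indeed}, otherwise $Z$ has pure dimension $z=v-2$, by Claim~1. No
component of $B$ of dimension $>n+\iota-3$ meets the image of $Z$, since over
such a component $Z$ would have dimension $>z$. The other components of $B$
occur in $[B]^{\rm vir}$ with positive multiplicities. Let $[\p(V)]^{\rm vir}$
be the pullback of $[B]^{\rm vir}$. By \cite[Prop.~14.1]{fu}, the class
\[
c_{2c_1}\bigl(V'^*\otimes\sco_{\p(V)}(1)\bigr)\cap[\p(V)]^{\rm vir}
\]
is represented by a nonzero effective cycle. Its degree with respect to
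$c_1(\sco_{\p(V)}(1))+tH_B$ is therefore positive, where $H_B$ is the Pl\"ucker
class and $t\gg0$.

This degree depends only on the Chern classes of $V$ and $V'$ in $\tH^*(B,\Q)$.
By Riemann--Roch for the $\p^1$-bundle $\rho$, these depend only on $\ch E$. So
the degree is unchanged when $E$ is replaced by $A$. For $A$ the scheme $Z$ is
empty and the degree is $0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:split}]
We may assume $r\ge2$. Put $\tau=(\iota-c_1)/r$. By Lemma~\ref{L:toeplitz}, all
elementary symmetric functions of the real numbers $a_i+\tau$ are positive.
Hence $a_i>-\tau$ for all $i$. Since $\xi+\tau h$ is ample, every line bundle
summand of $E|_L$ also has degree $>-\tau$, for every line $L$. Let $b$ be the
least of all these degrees and of the $a_i$. Then $c_1-rb<\iota$. After twisting
$E$ and $A$ by $\sco_M(-b)$ and applying Lemma~\ref{L:van}, we have:
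\begin{enumerate}
\item[(i)] $E$ is nef on lines and $c_1<\iota$;
\item[(ii)] $E$ has the rank and the Chern classes of $A$, and all $a_i\ge0$;
\item[(iii)] $\tH^q(E^*(k))=0$ for $q\ge2$ and $k\ge0$.
\end{enumerate}
We show by induction on $r+c_1$ that these three conditions imply $E\simeq A$,
in any rank $r\ge0$. There is nothing to prove when $r=0$.

\case{1} \emph{All $a_i$ are positive.}

\medskip\noindent
By Proposition~\ref{P:lines}, the pair $E(-1)$, $A(-1)$ again satisfies
(i)--(iii), and the induction hypothesis applies to it.

\case{2} \emph{Some $a_i$ is zero.}

\medskip\noindent
Write $A=A'\oplus\sco_M$. The line bundle $\sco_M(-a)$ has no cohomology for
$0<a<\iota$. So $\chi(E^*)=\chi(A^*)>0$, and (iii) gives $\tH^0(E^*)\ne0$. By
Lemma~\ref{L:surj} there is an exact sequence
\[
0\to E'\to E\to\sco_M\to0
\]
with $E'$ nef on lines. The dual sequence shows that $E'$ satisfies (iii), so
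$E'\simeq A'$ by induction. The sequence splits because $\tH^1(A')=0$.
\end{proof}

\section{The case $n$ odd}\label{S:odd}

We now prove that the Chern roots are integers. The hypotheses below are
slightly weaker than those of Theorem~\ref{T:main}, so that the next section can
apply the result to a hyperplane section. In Claim~1 we construct an auxiliary
polynomial by the box principle, in the manner of Thue and Siegel. In Claim~2 we
use that Schwarzenberger numbers of small modulus must vanish. De Concini and
Reichstein \cite[\S3]{dr} used these numbers in a similar way for Chern roots on
the unit circle.

\begin{prop}\label{P:odd}
Let $M$ be a smooth complete intersection of degree $d$ and odd dimension $n$,
with $n$ sufficiently large in terms of $d$. Let $E$ be a bundle on $M$ of rank
$r\le n-640\sqrt n\log n$. Assume that $E\langle\tau\rangle$ is ample for some
$\tau\in\Q$ with $c_1+r\tau\le n+2$. Then the Chern roots of $E$ are integers.
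\end{prop}

\begin{proof}
Suppose that there is a sequence of counterexamples with $d$ fixed and
$n\to\infty$. All estimates below are for large $n$ in this sequence. After
twisting $E$ we may assume $0\le\tau<1$. We use the notation of
Section~\ref{S:general}. Corollary~\ref{C:roots} gives
\begin{equation}\label{E:size}
|y_i|\le\frac{7n}{\min(i,m)}\qquad(1\le i\le r).
\end{equation}
Put
\[
\kappa=\lceil210\sqrt n\log n\rceil,\qquad W(x)=n^{3|x|}.
\]
Note that $r+3\kappa\le n$.

\claim{1} \emph{There is a nonzero integer valued polynomial $P$ of degree
$\le3\kappa$ such that $|P(y_i)|\,W(y_i)<1/n$ for all $i$.}

\medskip\noindent
\emph{Indeed}, consider the polynomials
\[
P_b(x)=\sum_{j=0}^{\kappa}b_j\binom{x+\kappa+j}{3\kappa},\qquad
b_j\in\Z,\quad|b_j|\le2^\kappa .
\]
The $\kappa+1$ binomial polynomials are linearly independent, since their
successive differences have distinct degrees. We have
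$\binom{3\kappa}{\kappa+j}\ge\binom{3\kappa}{\kappa}\ge3^\kappa$, so
Lemma~\ref{L:bin1} gives
\begin{equation}\label{E:Pb}
|P_b(x)|\le(\kappa+1)(2/3)^\kappa\,W(x)\le W(x).
\end{equation}

Put $l=\lceil\sqrt n\rceil$, so that $l\le m$. If $i>l$ then
$|y_i|\le7\sqrt n$ by \eqref{E:size}, hence $W(y_i)\le e^{\kappa/10}$. For these
indices every $P_b$ satisfies the required inequality, because
\[
(\kappa+1)(2/3)^\kappa e^{\kappa/5}<1/n .
\]

For the indices $i\le l$, \eqref{E:size} gives
$\sum\log W(y_i)\le21n(\log n)^2$. By \eqref{E:Pb}, the value $P_b(y_i)$ lies in
a fixed square of side $2W(y_i)$. Divide this square into at most
$(5nW(y_i)^2)^2$ squares of diameter $<1/(nW(y_i))$. The number of ways to
choose one small square for each $i\le l$ is at most
\[
\exp\bigl(2l\log(5n)+84n(\log n)^2\bigr)<2^{\kappa^2}.
\]
There are more than $2^{\kappa^2}$ vectors $b$ with $0\le b_j\le2^\kappa$. So
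two distinct such vectors $b,b'$ give values in the same small squares, and
$P=P_{b-b'}$ has the required property.

\claim{2} \emph{The Chern roots take at most $3\kappa$ distinct values.}

\medskip\noindent
\emph{Indeed}, put $Q_s(x)=\binom{x+\lfloor s/2\rfloor}{s}$. We show by
induction on $s$ that $\mu(PQ_s)=0$ for $0\le s<r$. By Claim~1 and
Lemma~\ref{L:bin1},
\begin{equation}\label{E:small}
|\mu(PQ_s)|<\binom{s}{\lfloor s/2\rfloor}^{-1}.
\end{equation}
If $s+3\kappa\le n/2$, then $\mu(PQ_s)$ is an integer by
Lemma~\ref{L:schw}(a), hence zero.

Otherwise $s>n/3$. By the induction hypothesis, $\mu(PQ)=0$ for all $Q$ of
degree $<s$. Therefore
\[
\sum_iP(y_i)(1+w)^{y_i}=\mu(PQ_s)\,w^s+\text{terms of higher degree}.
\]
Since $s\le n-3\kappa$, Lemma~\ref{L:schw}(b) shows that
$d^{3\kappa+1}\mu(PQ_s)$ is an integer. But
$\binom{s}{\lfloor s/2\rfloor}\ge2^s/(s+1)>d^{3\kappa+1}$, so this integer is
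zero by \eqref{E:small}.

Thus $\mu(PQ)=0$ for all $Q$ of degree $<r$. Taking for $Q$ a polynomial that
vanishes at all but one of the distinct values, we see that $P$ vanishes at
every Chern root. Claim~2 is proven.

\medskip

Let $k\le3\kappa$ be the number of distinct values, and put $s=n-(p+1)k$, so
that $s/n\to1$. Let $y$ be a Chern root which is not an integer, and let
$\delta$ be its degree over $\Q$. Let $\beta$ be given by
Lemma~\ref{L:isolate}. Writing $\mathrm N$ for the norm from $\Q(y)$ to $\Q$, we
have
\begin{equation}\label{E:beta}
\log|\mathrm N\beta|=O\bigl(\delta\sqrt n(\log n)^2\bigr).
\end{equation}
Moreover $\mathrm N(\beta Q_s(y))$ is an integer. It is nonzero, because the
zeros of $Q_s$ are integers.

\claim{3} \emph{$\delta\le2$.}

\medskip\noindent
\emph{Indeed}, pass to a subsequence as in Corollary~\ref{C:limit}. By
Lemma~\ref{L:bin2},
\[
\frac1n\log|Q_s(y_i)|\le2\alpha_i-\log2+o(1).
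\]
This is uniform in $i$: otherwise it would fail along a sequence of indices for
which $\alpha_i$, and hence $y_i/n$, converges. The conjugates of $y$ occur among
the $y_i$, with distinct indices, and $\sum\alpha_i\le1$. Using \eqref{E:beta}
we get
\[
0\le\frac1n\log|\mathrm N(\beta Q_s(y))|\le2-\delta(\log2-o(1)).
\]
As $3\log2>2$, the claim follows.

\claim{4} \emph{There is a prime $\ell=O(n^{1/3})$ such that $\mathrm N(y-j)$
has $\ell$-adic valuation $\le0$ for every $j\in\Z$.}

\medskip\noindent
\emph{Indeed}, if $\delta=1$, take a prime factor of the denominator of $y$. It
divides $d$.

If $\delta=2$, let $\Delta$ be the discriminant of the minimal polynomial of the
algebraic integer $dy$. It is not a square, and $|\Delta|=O(n^2)$ by
\eqref{E:size}. The Kronecker symbol of $\Delta$ induces a nontrivial character
modulo $2d|\Delta|$. By Remark~\ref{R:quoted}(c) there is a prime
$\ell=O(n^{1/3})$, not dividing $2d\Delta$, modulo which $\Delta$ is not a
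square. The minimal polynomial of $dy$ has no root modulo $\ell$. Hence the
integer $d^2\mathrm N(y-j)$ is prime to $\ell$ for every $j$. Claim~4 is proven.

\medskip

Now $s!\,Q_s(y)$ is a product of factors $y-j$. By Claim~4, the $\ell$-adic
valuation of $\mathrm N(Q_s(y))$ is at most $-\lfloor s/\ell\rfloor$. So the
nonzero integer $\mathrm N\beta$ is divisible by
$\ell^{\lfloor s/\ell\rfloor}$, and $\log|\mathrm N\beta|$ is at least a positive
constant times $n^{2/3}$. This contradicts \eqref{E:beta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} for $n$ odd]
Take $\tau=(\iota-c_1)/r$, so that $c_1+r\tau=\iota\le n+1$. By
Proposition~\ref{P:odd}, $E$ has the Chern classes of a split bundle of rank
$r$. By Theorem~\ref{T:split}, it splits.
\end{proof}

\section{The case $n$ even}\label{S:even}

When $n=2\nu$, the class $c_\nu(E)$ may have a primitive component, which is not
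seen on a hyperplane section. We show that this component is divisible by
$(\nu-1)!$, and that it is too small to be a nonzero class with this property.

\begin{proof}[Proof of Theorem~\ref{T:main} for $n$ even]
Put $\tau=(\iota-c_1)/r$, and let $M'$ be a smooth hyperplane section of $M$. We
have $\iota\le(n-1)+2$, so for large $n$ Proposition~\ref{P:odd} applies to
$E|_{M'}$. Let $a_1,\dots,a_r\in\Z$ be the Chern roots of $E|_{M'}$ and put
$A=\bigoplus\sco_M(a_i)$.

Restriction to $M'$ is injective on $\tH^{2k}(M,\Q)$ for $k\ne\nu,n$, and
$c_n(E)=0=c_n(A)$. Therefore
\[
c(E)=c(A)+\gamma,
\]
where $\gamma$ is a class of type $(\nu,\nu)$ that vanishes on $M'$. In
particular $h\gamma=0$. By Theorem~\ref{T:split} it suffices to prove that
$\gamma=0$.

\claim{1} \emph{If $\gamma\ne0$ then $|\int_M\gamma^2|\ge(\nu-1)!^2$.}

\medskip\noindent
\emph{Indeed}, by Newton's formulas the first nonzero component of
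$\ch E-\ch A$ is $\pm\gamma/(\nu-1)!$. This class is integral by
Remark~\ref{R:quoted}(d). It is primitive of type $(\nu,\nu)$, so its
self-intersection is a nonzero integer, by the Hodge--Riemann relations.

\claim{2} \emph{$|\int_M\gamma^2|\le e^{O(n)}$.}

\medskip\noindent
\emph{Indeed}, let $\sigma_k$ be the elementary symmetric functions of the real
numbers $a_i+\tau$. Lemma~\ref{L:toeplitz}, applied on $M'$, shows that these
numbers are positive. Their sum is $\iota$, so
$0\le\sigma_k\le\iota^k/k!\le e^{n+1}$.

Since $h\gamma=0$, the Chern classes of $E\langle\tau\rangle$ are
$\tilde c_k=\sigma_kh^k$ for $k\ne\nu$, and
$\tilde c_\nu=\sigma_\nu h^\nu+\gamma$. By Remark~\ref{R:quoted}(a), the Schur
classes
\[
\begin{vmatrix}\tilde c_\nu&\tilde c_{\nu+1}\\
\tilde c_{\nu-1}&\tilde c_\nu\end{vmatrix}
\qquad\text{and}\qquad
\begin{vmatrix}\tilde c_\nu&\tilde c_{\nu+1}&\tilde c_{\nu+2}\\
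\tilde c_{\nu-2}&\tilde c_{\nu-1}&\tilde c_\nu\\
0&1&\tilde c_1\end{vmatrix}
\]
have nonnegative degree. They are equal to $S_1h^n+\gamma^2$ and
$S_2h^n-\gamma^2$, where $S_1$ and $S_2$ are the same determinants in the
$\sigma_k$. As $|S_1|,|S_2|\le e^{O(n)}$, the claim follows.

\medskip

For large $n$ the two claims force $\gamma=0$.
\end{proof}

\appendix
\section{Two estimates for binomial polynomials}

We prove here the elementary estimates used in Section~\ref{S:odd}. The first is
useful for $|x|$ small compared with $n$, the second for $x$ of the order of
$n$.

\begin{lemma}\label{L:bin1}
Let $n\ge21$, and let $s,t$ be integers with $0\le t<s\le n$ or $s=t=0$. Then,
for every $x\in\C$,
\[
\Bigl|\binom{x+t}{s}\Bigr|\le n^{3|x|}\binom st^{-1}.
\]
\end{lemma}

\begin{proof}
The case $s=0$ is clear. For $s>0$, the polynomial $s!\binom{x+t}{s}$ is the
product of the factors $x+j$ with $-(s-1-t)\le j\le t$. We have
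$|x|\le e^{|x|}$, and $|x+j|\le|j|e^{|x|/|j|}$ for $j\ne0$. So the product has
modulus at most
\[
t!\,(s-1-t)!\,e^{|x|(3+2\log n)}\le t!\,(s-t)!\,n^{3|x|}.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:bin2}
Consider a sequence of integers $s\le n$ and complex numbers $y$ such that
$n\to\infty$, $s/n\to1$ and $y/n\to\alpha\in[0,1]$. Then
\[
\limsup\frac1n\log\Bigl|\binom{y+\lfloor s/2\rfloor}{s}\Bigr|\le2\alpha-\log2 .
\]
\end{lemma}

\begin{proof}
Put $v=\alpha+\frac12$ and fix $\eta>0$. For large $n$ and $0\le j<s$, we have
$|y+\lfloor s/2\rfloor-j|\le n(|v-j/n|+\eta)$. Also $s!\ge(s/e)^s$. Passing to
the limit in the Riemann sums and then letting $\eta\to0$, we see that the upper
limit is at most
\[
\psi(v)=1+\int_0^1\log|v-z|\,dz=v\log v+(1-v)\log|1-v| .
\]
It remains to check that $\psi(v)-2v\le-1-\log2$ for $v\ge\frac12$.

On $[\frac12,1]$ the function $\psi$ is convex, and the inequality holds at both
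ends. On $[1,\infty)$ it is concave, with derivative $\log\frac{v}{v-1}$. There
the maximum of $\psi(v)-2v$ is attained when $v/(v-1)=e^2$, and it equals
$-\log(e^2-1)$. This is less than $-1-\log2$, because $e^2-1>2e$.
\end{proof}

\end{document}
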